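\documentclass[a4paper,11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Leray's flux problem with outlets]{Leray's flux problem in plane domains with outlets of arbitrary shape}
\author{Claude}
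\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the steady Navier--Stokes equations are solvable in a finitely connected Lipschitz plane domain with noncompact boundary, for all compactly supported boundary values and all prescribed fluxes at infinity such that the total flux is zero. No smallness or symmetry is assumed. The outlets may have any shape, provided that each outlet which carries flux lets a disc of some fixed radius pass to infinity. For large nonsymmetric fluxes through the holes, existence was previously known only for outlets of constant width. In the classical channel-like and paraboloidal outlets, the Dirichlet integral of our solution has the optimal growth. The proof combines a Saint-Venant principle in conformal coordinates with a level set identity for the total head pressure.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^2$ be a domain with locally Lipschitz boundary. We assume throughout that $\partial\Omega$ consists of $N\ge0$ closed curves $\Gamma_1,\dots,\Gamma_N$ and $M\ge1$ unbounded curves, whose union we denote by $\Gamma_0$. Thus $\Omega$ has $N$ holes and $M$ ends at infinity, called \emph{outlets}. We consider the problem
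\begin{equation}\label{eq:NS}
\begin{aligned}
-\nu\Delta u+(u\cdot\nabla)u+\nabla p=f,\qquad \divg u&=0 &&\text{in }\Omega,\\
u&=a &&\text{on }\partial\Omega,\\
\text{flux of $u$ through the $j$th outlet}&=F_j, && j=1,\dots,M.
\end{aligned}
\end{equation}
Here $a$ has compact support. If $\nn$ is the outer unit normal, incompressibility forces
\begin{equation}\label{eq:total}
\int_{\partial\Omega}a\cdot\nn+\sum_{j=1}^M F_j=0.
\end{equation}
Leray's flux problem for $\Omega$ asks whether this necessary condition is also sufficient.

Write $\delta(x)=\dist(x,\Gamma_0)$. We call an outlet \emph{passable} if $\delta$ has a positive lower bound on some curve that tends to infinity through this outlet. Our main result is the following.

\begin{thm}\label{thm:main}
Let $\nu>0$, let $a\in W^{1/2,2}(\partial\Omega,\R^2)$ and $f\in L^2(\Omega,\R^2)$ have bounded supports, and let $F_1,\dots,F_M\in\R$ satisfy \eqref{eq:total}. Suppose that every outlet with $F_j\ne0$ is passable. Then \eqref{eq:NS} has a weak solution $u\in W^{1,2}_\loc(\overline\Omega,\R^2)$.

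If, in addition, through every outlet with $F_j\neq 0$ there is a locally rectifiable curve $\sigma$ tending to infinity with $\int_\sigma\delta^{-3}\abs{\dd x}<\infty$, then $\nabla u\in L^2(\Omega)$.
\end{thm}

The outlets may widen, oscillate, spiral, or have side chambers of any size, and no uniformity is required of the Lipschitz constants of $\partial\Omega$. The second statement covers, for example, half-planes, sectors, and aperture domains with finitely many holes.

In narrower outlets a nonzero flux makes the Dirichlet integral infinite. For the outlets usually considered in the literature, we obtain its growth rate.

\begin{thm}\label{thm:growth}
Suppose that, in suitable Cartesian coordinates, the $j$th outlet has the form
\[
D=\{x: x_1>0,\ g_-(x_1)<x_2<g_+(x_1)\}\subset\Omega,
\]
where $g_\pm$ are Lipschitz functions with graphs in $\Gamma_0$, and $g=g_+-g_-$ has a positive lower bound. Then this outlet is passable, and the solution constructed for Theorem \ref{thm:main} satisfies
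\[
\int_{D\cap\{y<x_1<y'\}}\abs{\nabla u}^2\le C\Bigl(1+F_j^2\int_y^{y'}\frac{\dd x_1}{g(x_1)^3}\Bigr)
\qquad\text{for all } 0\le y<y',
\]
with $C$ independent of $y$ and $y'$.
\end{thm}

This rate cannot be improved. On every cross-section beyond the support of $a$, the Cauchy--Schwarz and Poincar\'e inequalities give $F_j^2\le g^3\int\abs{\partial_2u}^2\dd x_2$.

\subsection{The flux problem in bounded domains}
Leray \cite{Leray} solved the nonhomogeneous problem in a bounded domain when the flux of $a$ through each boundary component vanishes. In that case $a$ has solenoidal extensions whose contribution to the nonlinear term is arbitrarily small. For general fluxes such extensions need not exist \cite{Takeshita}.

The bounded plane case was settled by Korobkov, Pileckas, and Russo \cite{KPR}, who combined Leray's argument by contradiction with a study of the level lines of the total head pressure. A simplified proof is given in their monograph \cite{KPRbook}. Korobkov, Lyu, and Weng \cite{KLW} found a level set argument for helical flows that does not use Bernoulli's law. Zhang \cite{Zhang} has recently treated bounded Lipschitz domains with data in the energy class.

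\subsection{Domains with outlets}
Heywood \cite{Heywood} showed that in domains with several outlets one must prescribe additional quantities, such as the fluxes $F_j$. For $a=0$, Ladyzhenskaya and Solonnikov \cite{LS} constructed solutions with arbitrary $F_j$ in outlets of regular shape, and introduced the Saint-Venant estimates on which the later theory rests.

For $a\ne0$, the obstacle is again the flux through the holes. Neustupa \cite{Neustupa} and Kaulakyt\.e and Pileckas \cite{KP} proved existence when these fluxes are small. Morimoto and Fujita \cite{MF}, Chipot, Kaulakyt\.e, Pileckas, and Xue \cite{CKPX}, and Kaulakyt\.e and Xue \cite{KX} allowed them to be large, but assumed that the domain and the data have a mirror symmetry. The closest result to ours is due to Gazzola, Korobkov, Ren, and Sperone \cite{GKRS}, who removed both restrictions for junctions of channels of constant width.

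To our knowledge, the problem with large nonsymmetric fluxes through the holes has remained open for all other outlets, including paraboloidal ones. Theorem \ref{thm:main} resolves it for all passable outlets. This generality of shapes appears to be new even when $N=0$ and $a=0$. Some narrowing outlets can be included as well; see Remark \ref{rem:narrow}. We do not treat data with unbounded support, and we make no claim about convergence to Poiseuille flow, which is a different problem also named after Leray.

\subsection{The plan of the proof}
We solve the problem in $\Omega\cap B_R$, where $B_R=\{\abs x<R\}$, and look for a bound near the holes that is independent of $R$. There are two steps.

First, we show that an outlet can feed only a bounded amount of energy into the rest of the domain, however large the solution is. We follow the scheme of \cite{LS}, but an outlet of arbitrary shape has no natural cross-sections and no uniform pressure estimates. We therefore fill in the holes and map the resulting domain conformally onto a strip; such maps were used for channel flows by Amick and Fraenkel \cite{AF}. A length--area argument provides cross-cuts near which the stream function can be cut off, with constants independent of the geometry.

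If the bound near the holes fails, the first step leads to a vanishing viscosity limit with \emph{finite} Dirichlet integral. The second step is to rule out this limit.

\begin{prop}\label{prop:limit}
Let $A\in W^{1,2}_\loc(\overline\Omega,\R^2)$ be solenoidal, with $\delta\abs A$ bounded outside a bounded set. Let $0<\nu_k\to0$, $R_k\to\infty$, $\lambda_k\to\lambda\in[0,1]$, and $\norm{f_k}_{L^2(\Omega)}=o(\nu_k)$. Let $v_k$ be solenoidal fields with zero trace that converge weakly in $W^{1,2}_\loc(\overline\Omega,\R^2)$ to a field $v$ with $\nabla v\in L^2(\Omega)$. Suppose that $u_k=v_k+\nu_k\lambda_kA$ is a weak solution of
\begin{equation}\label{eq:NSk}
-\nu_k\Delta u_k+(u_k\cdot\nabla)u_k+\nabla p_k=f_k\qquad\text{in }\Omega\cap B_{R_k},
\end{equation}
and that for every $R>0$,
\begin{equation}\label{eq:work}
\limsup_{k\to\infty}\int_{\Omega\cap B_R}\abs{\nabla v_k}^2\le W:=\lambda\int_\Omega(v\cdot\nabla)v\cdot A .
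\end{equation}
Then $W=0$.
\end{prop}

As in \cite{KPR,KPRbook,KLW}, the proof studies the levels of the head pressure $\Phi_k=p_k+\abs{u_k}^2/2$. Its equation contains the large term $\nu_k^{-1}u_k\cdot\nabla\Phi_k$. This is a null Lagrangian in $\Phi_k$, and it remains one when weighted by a function of $\Phi_k$. Its weighted integral therefore sees only the boundary fluxes, which are of order $\nu_k$. The Riemann map provides closed curves on which $\Phi_k$ is almost constant and which cut off all the walls and outlets at once. This lets us treat $\Gamma_0$ together with infinity as a single boundary component.

\subsection{The organization of this article}
Section \ref{sect:prelim} contains the conformal estimates and the extension of the data. In Section \ref{sect:energy}, we bound the energy transport in the outlets. Proposition \ref{prop:limit} is proved in Section \ref{sect:limit}, and Theorems \ref{thm:main} and \ref{thm:growth} in Section \ref{sect:main}.

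\section{Preliminaries}\label{sect:prelim}

We write $u^\perp=(-u_2,u_1)$, $\nabla^\perp=(-\partial_2,\partial_1)$, and $\curl u=\partial_1u_2-\partial_2u_1$. The notation $X\approx Y$ means $C^{-1}Y\le X\le CY$. We fix a smooth non-decreasing function $\vartheta$ with $\vartheta=0$ on $(-\infty,0]$ and $\vartheta=1$ on $[1,\infty)$. Fields with zero trace are extended by zero.

The space $W^{1,2}_\loc(\overline\Omega)$ consists of the functions that lie in $W^{1,2}(\Omega\cap B_R)$ for all $R$. In a \emph{weak solution}, the momentum equation is tested with smooth compactly supported solenoidal fields, and the boundary values are traces. The flux through the $j$th outlet is $\int_\Omega u\cdot\nabla\theta$, where $\theta$ is locally Lipschitz on $\overline\Omega$, equals $1$ near infinity in that outlet, and vanishes near infinity in the other outlets and on the support of $a$. By the divergence theorem, the choice of $\theta$ does not matter.

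Every bounded subset of $\Omega$ lies in a connected finite union of bounded Lipschitz subdomains of $\Omega$. We use two standard consequences; see \cite[Chapter III]{Galdi}. First, an $L^2$-function with bounded support and zero integral is the divergence of a $W^{1,2}_0(\Omega)$-field with bounded support. Second, on such a union, the $L^2$-norm of a function modulo constants is bounded by a constant times the $W^{-1,2}$-norm of its gradient.

\subsection{Conformal coordinates}
Let $K_i$ be the compact region bounded by $\Gamma_i$, and let $U=\Omega\cup K_1\cup\dots\cup K_N$. Then $U$ is simply connected and $\partial U=\Gamma_0$. In the Riemann sphere, its boundary consists of $M$ Jordan curves that meet only at $\infty$. By Carath\'eodory's theory \cite[Chapter 2]{Pommerenke}, a Riemann map $\D\to U$ extends to a homeomorphism $\overline\D\setminus\{\zeta_1,\dots,\zeta_M\}\to\overline U$, and tends to $\infty$ at the points $\zeta_j\in\partial\D$. These points correspond to the outlets.

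Fix an outlet, and let $\varphi$ be a conformal map of the strip $\R\times(-1,1)$ onto $U$ that takes the end $+\infty$ to this outlet. We denote points of the strip by $w=(s,t)$ and put $d=1-\abs t$. We identify functions on $U$ with functions on the strip by means of $\varphi$. The symbol $\nabla$, and integrals without an indicated measure, always refer to the physical variable $x$.

By Koebe's theorems \cite[Chapter 1]{Pommerenke},
\begin{equation}\label{eq:Koebe}
\tfrac14 d\abs{\varphi'}\le\delta\le4d\abs{\varphi'},\qquad d\abs{\varphi''}\le4\abs{\varphi'}.
\end{equation}
Hence $\delta^{-2}\dd x\approx d^{-2}\dd w$ and $\abs{\nabla s}\le4/\delta$. Both $\delta$ and $\abs{\varphi'}$ vary by at most a bounded factor on each disc $\abs{w-w_0}\le d(w_0)/2$. Moreover, for smooth $\eta$,
\begin{equation}\label{eq:transfer}
\delta\abs{\nabla\eta}+\delta^2\abs{\nabla^2\eta}\le C\bigl(d\abs{\nabla_w\eta}+d^2\abs{\nabla_w^2\eta}\bigr).
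\end{equation}
These constants, and those in the next three results, are absolute.

\begin{lemma}\label{lem:segments}
Let $w_0=(s_0,t_0)$ with $0\le t_0<1$, and let $I$ be the interval $\abs{s-s_0}<d(w_0)/4$. For all $s\in I$ outside a set of measure at most $\abs I/4$, we have
\[
\delta(s,t)\le C\delta(w_0)\qquad\text{for all }t\in[t_0,1).
\]
The reflected statement holds for $t_0\le0$.
\end{lemma}

\begin{proof}
Let $x^*\in\Gamma_0$ be a point nearest to $\varphi(w_0)$, and put
\[
\Lambda(x)=\log\Bigl(1+\log^+\frac{\abs{x-x^*}}{\delta(w_0)}\Bigr).
\]
Then $\int_{\R^2}\abs{\nabla\Lambda}^2=2\pi$. Since the Dirichlet integral is conformally invariant,
\[
\int_I\int_{t_0}^1\abs{\partial_t\Lambda}\dd t\dd s\le\bigl(2\pi\abs I\, d(w_0)\bigr)^{1/2}\le4\abs I.
\]
So the inner integral is at most $16$ outside a set of measure at most $\abs I/4$. On $I\times\{t_0\}$ we have $\Lambda\le C$ by \eqref{eq:Koebe}. Thus $\Lambda\le C+16$ on the remaining vertical segments. The claim follows, as $\delta(x)\le\abs{x-x^*}$.
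\end{proof}

For integers $m$, we define the cells of the outlet and their widths by
\[
Q_m=\{m<s<m+1\}\subset U,\qquad \ell_m=\delta(m+\tfrac12,0).
\]
By \eqref{eq:Koebe}, $\ell_{m+1}\approx\ell_m$. Applying Lemma \ref{lem:segments} at $(m+\frac12,0)$ in both directions, we find $c_m\in(m+\frac14,m+\frac34)$ such that
\begin{equation}\label{eq:gate}
\delta\le C\ell_m\qquad\text{on the whole cross-cut }\{s=c_m\}.
\end{equation}

\begin{cor}\label{cor:curves}
Let $m<n$, and let $\sigma$ be a curve in $U$ that joins $\{s\le m\}$ to $\{s\ge n\}$. Then $\min_\sigma\delta\le C\ell_i$ for $m\le i<n$. If $\sigma$ is rectifiable, then also
\[
\sum_{i=m}^{n-1}\ell_i^{-2}\le C\int_\sigma\delta^{-3}\abs{\dd x}.
\]
\end{cor}

\begin{proof}
The curve meets $\{s=c_i\}$ at some point $w_i$, and $\delta(w_i)\le C\ell_i$. The disc $\abs{w-w_i}<d(w_i)/4$ lies in $Q_i$. The part of $\sigma$ in this disc has physical length at least $\delta(w_i)/C$, and $\delta\approx\delta(w_i)$ there. It therefore contributes at least $\ell_i^{-2}/C$ to the integral.
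\end{proof}

When several outlets are involved, we add the index $j$ to this notation. After translating the coordinates $s_j$, we may assume that the sets $D_j=\{s_j>0\}$ have disjoint closures, which avoid the holes and the supports of $a$ and $f$. For $m\ge0$, the cells $Q_{j,m}$ and the sets
\[
\Omega_m=\Omega\setminus\bigcup_{j=1}^M\{s_j>m\}
\]
are then bounded. Every bounded subset of $\Omega$ lies in some $\Omega_m$.

\subsection{Hardy inequalities}
The first inequality below is a localized form of Ancona's Hardy inequality for simply connected domains \cite{Ancona}. The second will replace pressure estimates in the outlets.

\begin{lemma}\label{lem:Hardy}
For $v\in C_c^\infty(U,\R^2)$ and $\psi\in C_c^\infty(U)$,
\[
\int_{Q_m}\frac{\abs v^2}{\delta^2}\le C\int_{Q_m}\abs{\nabla v}^2,
\qquad
\int_{Q_m}\frac{\psi^2}{\delta^4}\le C\int_{Q_{m-1}\cup Q_m\cup Q_{m+1}}\abs{\nabla^2\psi}^2.
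\]
\end{lemma}

\begin{proof}
The one-dimensional Hardy inequality gives $\int\abs v^2d^{-2}\dd t\le4\int\abs{\partial_tv}^2\dd t$ for each $s$. Integrating in $s$, we get the first claim.

For the second, let $q=\abs{\nabla\psi}/d$, so that $\abs{\nabla_w\psi}\le4\delta q$. Take $w_0$ with $t_0\ge0$, and let $s\in I$ be one of the good values in Lemma \ref{lem:segments}. We integrate $\nabla_w\psi$ horizontally from $w_0$ to $(s,t_0)$, and then vertically to the boundary. Along this path $\delta\le C\delta(w_0)$. Averaging over the good values of $s$ yields
\[
\frac{\abs{\psi(w_0)}}{\delta(w_0)d(w_0)}\le\frac C{\abs I}\int_I\Bigl(q(s,t_0)+\frac1{1-t_0}\int_{t_0}^1q(s,t)\dd t\Bigr)\dd s.
\]
We square this, use Jensen's inequality, and integrate over $s_0\in(m,m+1)$ and $t_0\in(0,1)$. The averaging operator in $t$ is bounded on $L^2(0,1)$ by Hardy's inequality. Together with the same estimate for $t_0\le0$, this gives
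\[
\int_{\{m<s<m+1\}}\frac{\psi^2}{\delta^2d^2}\dd w\le C\int_{\{m-1<s<m+2\}}\frac{\abs{\nabla\psi}^2}{d^2}\dd w.
\]
It remains to use $d^{-2}\dd w\approx\delta^{-2}\dd x$ and the first claim with $v=\nabla\psi$.
\end{proof}

For $m\ge0$, the first inequality extends by approximation to every field $v\in W^{1,2}_\loc(\overline\Omega,\R^2)$ with zero trace. The usual Hardy inequality at a Lipschitz boundary also shows that $v/\dist(\cdot,\partial\Omega)$ is square integrable on bounded sets. Hence, for such fields,
\begin{equation}\label{eq:globalHardy}
\nabla v\in L^2(\Omega)\quad\Longrightarrow\quad v/\delta\in L^2(\Omega).
\end{equation}
In particular, the integral defining $W$ in \eqref{eq:work} converges absolutely.

\subsection{Extension of the data}
We put $r_{j,m}=F_j^2\ell_{j,m}^{-2}$. The following is Hopf's logarithmic cutoff construction, carried out in the strip.

\begin{lemma}\label{lem:extension}
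Assume \eqref{eq:total}, and let $\eps>0$. There is a solenoidal $A\in W^{1,2}_\loc(\overline\Omega,\R^2)$ with trace $a$ and fluxes $F_j$ such that, after a further translation of the coordinates $s_j$,
\begin{equation}\label{eq:A}
\delta\abs A\le\eps\quad\text{in }D_j,\qquad \int_{Q_{j,m}}\abs{\nabla A}^2\le Cr_{j,m}\quad\text{for }m\ge0.
\end{equation}
Here $C$ depends only on $\eps$ and the numbers $F_j$.
\end{lemma}

\begin{proof}
For a small $\eps'>0$, define in the coordinates of the $j$th outlet
\[
\Theta_j=\vartheta\Bigl(\eps'\log\frac{1-t}{1+t}\Bigr),\qquad V_j=\vartheta(s)\nabla^\perp\Theta_j .
\]
The function $\Theta_j$ decreases from $1$ to $0$ as $t$ increases, and its gradient is supported in a strip $\abs t\le t(\eps')<1$. By \eqref{eq:transfer}, $\delta\abs{\nabla\Theta_j}+\delta^2\abs{\nabla^2\Theta_j}\le C\eps'$. For any function $\theta$, we have
\[
\nabla^\perp\Theta_j\cdot\nabla\theta\dd x=-\partial_t\Theta_j\,\partial_s\theta\dd w.
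\]
Hence $V_j$ has flux $1$ through the $j$th outlet, and $\divg V_j\in C_c^\infty(\Omega)$ has integral $1$.

Let $\tilde a\in W^{1,2}(\Omega,\R^2)$ be an extension of $a$ with bounded support. The divergence of $\tilde a+\sum_jF_jV_j$ has bounded support, and its integral is zero by \eqref{eq:total}. Subtracting a $W^{1,2}_0$-field with bounded support and the same divergence, we obtain $A$.

We now translate $s_j$ so that $A=F_j\nabla^\perp\Theta_j$ in $D_j$, and define the cells, their widths, and their cross-cuts in the new coordinates. The first bound in \eqref{eq:A} holds if $\eps'$ is small. The part of $Q_{j,m}$ where $\abs t\le t(\eps')$ has area at most $C\ell_{j,m}^2$, and $\delta\approx\ell_{j,m}$ there, with constants depending on $\eps'$. This gives the second bound.
\end{proof}

By Lemma \ref{lem:Hardy}, we may fix $\eps\le1$, and with it $A$, so that
\begin{equation}\label{eq:Hopf}
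\int_{Q_{j,m}}\abs v\abs{\nabla v}\abs A\le\frac14\int_{Q_{j,m}}\abs{\nabla v}^2
\end{equation}
for all $j$, all $m\ge0$, and all $v$ with zero trace.

\section{Energy transport in the outlets}\label{sect:energy}

In this section we work under the assumptions of Theorem \ref{thm:main}. Dividing $u$, $a$, and $F_j$ by $\nu$, and $f$ by $\nu^2$, we may assume that $\nu=1$. Passability and Corollary \ref{cor:curves} give
\begin{equation}\label{eq:rbounded}
\sup_{j,\,m\ge0}r_{j,m}<\infty.
\end{equation}

\subsection{Solenoidal cutoffs}
Let $H_R$ be the closure, in the Dirichlet norm, of the solenoidal fields in $C_c^\infty(\Omega\cap B_R,\R^2)$. The complement of $U\cap B_R$ is connected, so each of these smooth fields equals $\nabla^\perp\psi$ for some $\psi\in C_c^\infty(U\cap B_R)$. Thus every $v\in H_R$ has a stream function $\psi\in W^{2,2}_0(U\cap B_R)$, to which Lemma \ref{lem:Hardy} applies.

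Fix an outlet. For $m\ge1$, define
\[
\eta_m=\vartheta\Bigl(\frac{8(s-c_m)}{1-t^2}\Bigr),\qquad Z_m=\Bigl\{0\le s-c_m\le\frac{1-t^2}8\Bigr\}\subset Q_m.
\]
Then $\eta_m=0$ for $s\le m$, $\eta_m=1$ for $s\ge m+1$, and $\nabla\eta_m=0$ outside $Z_m$. Since $s-c_m\le d/4$ in $Z_m$, we get from \eqref{eq:transfer} and \eqref{eq:gate} that
\begin{equation}\label{eq:eta}
\delta\abs{\nabla\eta_m}+\delta^2\abs{\nabla^2\eta_m}\le C\quad\text{and}\quad\delta\le C\ell_m\qquad\text{in }Z_m.
\end{equation}
For $v=\nabla^\perp\psi\in H_R$, we write
\[
E_m=\int_{Q_m}\abs{\nabla v}^2,\qquad E_m^*=E_{m-1}+E_m+E_{m+1},\qquad h=\frac{\abs v}\delta+\frac{\abs\psi}{\delta^2}.
\]

\begin{lemma}\label{lem:cutoff}
For $v\in H_R$ and $m\ge1$, we have $\nabla^\perp(\eta_m\psi)\in H_R$, and
\[
\norm h_{L^2(Z_m)}^2\le CE_m^*,\qquad \norm{\delta h}_{L^4(Z_m)}^2\le C\ell_mE_m^*.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:Hardy}, the first estimate holds even on $Q_m$. Together with \eqref{eq:eta}, it shows that $v\mapsto\nabla^\perp(\eta_m\psi)$ is bounded in the Dirichlet norm. This map preserves the smooth fields that define $H_R$, because $\eta_m$ vanishes near the holes. Hence it preserves $H_R$.

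Next, cover $Z_m$ with bounded overlap by Euclidean discs $P$ with centers $x\in Z_m$ and radii $\rho=\delta(x)/100$. Since $\abs{\nabla s}\le4/\delta$, these discs lie in $Q_m$. Sobolev's inequality, applied to $v$ and to $\psi/\rho$, gives
\[
\norm{\delta h}_{L^4(P)}^2\le C\rho\int_P\bigl(\abs{\nabla v}^2+h^2\bigr).
\]
By \eqref{eq:eta}, $\rho\le C\ell_m$. Summing over the discs proves the second estimate.
\end{proof}

\subsection{A Saint-Venant principle}
Let $\lambda\in[0,1]$. We call $v\in H_R$ an \emph{$(R,\lambda)$-solution} if $u=A+v$ satisfies
\begin{equation}\label{eq:truncated}
\int_\Omega\bigl(\nabla u:\nabla\xi+\lambda(u\cdot\nabla)u\cdot\xi-f\cdot\xi\bigr)=0\qquad\text{for all }\xi\in H_R.
\end{equation}
From now on, constants may depend on $\Omega$ and the data, but not on $R$, $\lambda$, or $v$. They depend on $m$ only when this is indicated.

For $\xi=v$, the integrand in \eqref{eq:truncated} equals
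\begin{equation}\label{eq:split}
\cE+\lambda\divg\bigl(\tfrac12\abs v^2u+(A\cdot v)v\bigr),
\end{equation}
where
\[
\cE=\abs{\nabla v}^2-\lambda(v\cdot\nabla)v\cdot A+\nabla A:\nabla v+\lambda(A\cdot\nabla)A\cdot v-f\cdot v.
\]
In particular, $\int_\Omega\cE=0$. We consider the tails
\[
T_{j,m}=\int_{\{s_j>m\}}\cE .
\]

\begin{prop}\label{prop:tails}
Every $(R,\lambda)$-solution satisfies
\[
-C\le T_{j,m}\le T_{j,0}+C\qquad\text{for all $j$ and all }m\ge0.
\]
Consequently, $\int_{\Omega_m}\cE\le C$ for all $m\ge0$.
\end{prop}

\begin{proof}
We drop the index $j$. By \eqref{eq:A}, \eqref{eq:Hopf}, and Lemma \ref{lem:Hardy},
\begin{equation}\label{eq:cell}
\frac12E_m-Cr_m\le\int_{Q_m}\cE\le\int_{Q_m}\abs\cE\le C(E_m+r_m)\qquad\text{for }m\ge0.
\end{equation}

Let $m\ge1$. We test \eqref{eq:truncated} with $\xi=\nabla^\perp(\eta_m\psi)=\eta_mv+\psi\nabla^\perp\eta_m$, and integrate the divergence in \eqref{eq:split} by parts. Apart from $\int\eta_m\cE$, all terms contain a derivative of $\eta_m$. Hence \eqref{eq:eta} gives
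\[
\Bigl|\int_\Omega\eta_m\cE\Bigr|\le C\int_{Z_m}\Bigl(\abs{\nabla u}h+\frac{\abs v^2(\abs u+\abs A)}\delta+\frac{\abs\psi\abs u\abs{\nabla u}}\delta\Bigr).
\]
Here $\abs v\le\delta h$, $\abs\psi\le\delta^2h$, and $\abs A\le1/\delta$. By Lemma \ref{lem:cutoff},
\begin{equation}\label{eq:through}
\begin{aligned}
\Bigl|\int_\Omega\eta_m\cE\Bigr|&\le C\int_{Z_m}(\abs{\nabla u}+h)(h+\delta^2h^2)\\
&\le C(E_m^*+r_m)^{1/2}\bigl((E_m^*)^{1/2}+\ell_mE_m^*\bigr).
\end{aligned}
\end{equation}

Since $r_{m\pm1}\approx r_m$, the lower bound in \eqref{eq:cell} provides a constant $C_1$ such that
\begin{equation}\label{eq:alt1}
T_{m+2}\le T_{m-1}-(r_{m-1}+r_m+r_{m+1})\qquad\text{if }E_m^*\ge C_1r_m.
\end{equation}
If instead $E_m^*<C_1r_m$, then the right hand side of \eqref{eq:through} is at most $Cr_m$, because $\ell_mr_m^{1/2}=\abs{F_j}$. By \eqref{eq:cell}, both $T_{m-1}$ and $T_{m+2}$ then differ from $\int\eta_m\cE$ by at most $Cr_m$. Thus
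\begin{equation}\label{eq:alt2}
\abs{T_{m-1}}+\abs{T_{m+2}}\le C_2r_{m-1}\qquad\text{if }E_m^*<C_1r_m.
\end{equation}

Let $L=C_2\sup_mr_m$, which is finite by \eqref{eq:rbounded}. In both cases,
\[
T_{m-1}\ge\min(T_{m+2},-L)\qquad\text{and}\qquad T_{m+2}\le\max(T_{m-1},L).
\]
Since $v$ has bounded support, $T_m=0$ for all large $m$. Downward induction gives $T_m\ge-L$ for every $m\ge0$. Upward induction gives $T_m\le\max(T_0,T_1,T_2,L)$. This is at most $T_0+C$, because $T_{m+1}\le T_m+Cr_m$ by \eqref{eq:cell} and $T_0\ge-L$. The last claim follows from $\int_{\Omega_m}\cE=-\sum_jT_{j,m}$.
\end{proof}

\section{Proof of Proposition \ref{prop:limit}}\label{sect:limit}

In this section we assume the hypotheses of Proposition \ref{prop:limit}, and pass to subsequences freely. We write
\[
\omega_k=\curl u_k,\qquad \Phi_k=p_k+\tfrac12\abs{u_k}^2,\qquad \alpha_i=\int_{\Gamma_i}A\cdot\nn\quad(1\le i\le N).
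\]
Statements on a bounded subset of $\Omega$ are understood for large $k$.

On bounded sets, $u_k\to v$ in every $L^q$ with $q<\infty$. We normalize $p_k$ to have mean zero on a fixed disc in $\Omega$. By \eqref{eq:NSk}, the pressures are bounded in $L^2_\loc(\overline\Omega)$. We may thus assume that they converge weakly to a function $p$, and then
\begin{equation}\label{eq:Euler}
\nabla p=-(v\cdot\nabla)v.
\end{equation}
Hence $p$ and $\Phi=p+\abs v^2/2$ belong to $W^{1,3/2}_\loc(\overline\Omega)$.

By interior regularity, $u_k\in W^{2,2}_\loc$ and $\Phi_k\in W^{1,2}_\loc$ in $\Omega\cap B_{R_k}$. Moreover, $\Delta p_k=\divg(f_k-(u_k\cdot\nabla)u_k)$, so $\Phi_k$ is bounded in $W^{1,3/2}$ on compact subsets of $\Omega$. It converges there to $\Phi$ in $L^1$.

\subsection{Boundary values of the pressure}
Let $\phi_0\colon\D\to U$ be a Riemann map, and put $\delta_0=\delta$. For $i\ge1$, let $\phi_i$ map $\D$ conformally onto the complement of $K_i$ in the Riemann sphere, with $\phi_i(0)=\infty$, and put $\delta_i=\dist(\cdot,K_i)$. If $\rho_0<1$ is close to $1$, the collars
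\[
S_i=\phi_i(\{\rho_0<\abs z<1\}),\qquad i=0,\dots,N,
\]
are disjoint subsets of $\Omega$. By Koebe's theorem, $\delta_i\circ\phi_i\approx(1-\abs z)\abs{\phi_i'}$ for $\rho_0<\abs z<1$. Each collar is foliated by the analytic Jordan curves $\gamma_i(\rho)=\phi_i(\{\abs z=\rho\})$. Note that $S_0$ is the complement of a compact set in $U$, so it contains the far parts of all the outlets.

In bounded domains, the constancy of the pressure on boundary components is due to Kapitanskii and Pileckas \cite{KaP} and to Amick \cite{Amick}. The next lemma gives a single constant for all of $\Gamma_0$.

\begin{lemma}\label{lem:constants}
There are constants $\pi_0,\dots,\pi_N$ such that
\begin{equation}\label{eq:constants}
\int_{S_i}\frac{\abs{\Phi-\pi_i}+\abs{p-\pi_i}}{\delta_i^2}<\infty.
\end{equation}
In particular, $p$ and $\Phi$ have trace $\pi_i$ on $\Gamma_i$. For all $\eps>0$ and $\rho_1\in(\rho_0,1)$, the radii $\rho\in(\rho_1,1)$ such that $\abs{\Phi-\pi_i}<\eps$ on $\gamma_i(\rho)$ form a set of positive measure.
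\end{lemma}

\begin{proof}
We have $\abs{\nabla\Phi}\le2\abs v\abs{\nabla v}$, and $v/\delta_i\in L^2(S_i)$ by \eqref{eq:globalHardy} and the local Hardy inequality. For $P=\Phi\circ\phi_i$, it follows that
\[
\int_{\rho_0<\abs z<1}\frac{\abs{\nabla_zP}}{1-\abs z}\dd z\approx\int_{S_i}\frac{\abs{\nabla\Phi}}{\delta_i}<\infty.
\]
The function $(1-\rho)^{-1}$ is not integrable. So, in every interval $(\rho_1,1)$, the radii with $\int_{\abs z=\rho}\abs{\nabla_zP}<\eps/2$ form a set of positive measure.

Since $P$ is a $W^{1,1}$-function on the annulus, its restrictions to the circles converge in $L^1$ to its trace on $\partial\D$. Their oscillation tends to zero along a sequence of radii, so the trace is a constant $\pi_i$. The last claim follows.

Next, $\abs{P(\rho e^{\mathrm i\theta})-\pi_i}\le\int_\rho^1\abs{\nabla_zP(\rho'e^{\mathrm i\theta})}\dd\rho'$. Fubini's theorem then shows that $\abs{P-\pi_i}/(1-\abs z)^2$ is integrable. This gives \eqref{eq:constants} for $\Phi$, and hence for $p=\Phi-\abs v^2/2$.
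\end{proof}

Subtracting a constant from $p$ and from all $p_k$, we assume from now on that $\pi_0=0$.

\begin{lemma}\label{lem:work}
We have $W=-\lambda\sum_{i=1}^N\pi_i\alpha_i$. For every compact set $K\subset U$,
\[
\limsup_{k\to\infty}\int_{K\cap\Omega}\omega_k^2\le W.
\]
\end{lemma}

\begin{proof}
For large $n$, define $\tau_n\in C_c^\infty(U)$ by $\tau_n(\phi_0(z))=\vartheta(n(1-\abs z)-1)$. Then $\abs{\nabla\tau_n}\le C/\delta$, and $\tau_n=1$ on any given compact subset of $U$ once $n$ is large.

Let $\chi\in C_c^\infty(\R^2)$ equal $1$ on a disc that contains the holes and outside which $\delta\abs A$ is bounded. The divergence theorem gives $\int_\Omega\nabla(\chi p)\cdot A=\sum_i\pi_i\alpha_i$. We also have $\int_\Omega\nabla(\tau_n(1-\chi)p)\cdot A=0$. In this identity, the term containing $\nabla\tau_n$ is supported in $S_0$ and dominated by $C\abs p/\delta^2$. Its integral tends to zero by \eqref{eq:constants}. Therefore $\int_\Omega\nabla p\cdot A=\sum_i\pi_i\alpha_i$, and the first claim follows from \eqref{eq:Euler}.

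Since $v_k$ is solenoidal, $(\curl v_k)^2=\abs{\nabla v_k}^2+2\det\nabla v_k$. Integrating the determinant by parts, we obtain
\[
\int\tau_n(\curl v_k)^2\le\int\tau_n\abs{\nabla v_k}^2+C\int\abs{\nabla\tau_n}\abs{v_k}\abs{\nabla v_k}.
\]
On bounded sets, $\omega_k-\curl v_k\to0$ in $L^2$. Hence \eqref{eq:work} yields
\[
\limsup_{k\to\infty}\int_\Omega\tau_n\omega_k^2\le W+CW^{1/2}\Bigl(\int\abs{\nabla\tau_n}^2\abs v^2\Bigr)^{1/2}.
\]
The last integral tends to zero as $n\to\infty$ by \eqref{eq:globalHardy}.
\end{proof}

\subsection{A level set identity}
We now weight the equation for $\Phi_k$ by a function of $\Phi_k$. The cancellation we use is the version with boundary fluxes of the identity $\int\beta(\Phi)\,u\cdot\nabla\Phi=0$ for solenoidal $u$ and for $\Phi$ with zero trace; see e.g.\ \cite[Section 2.3]{KO} for identities of this type.

\begin{lemma}\label{lem:identity}
Let $\beta\in C^\infty(\R)$ satisfy $\beta(0)=0$, and suppose that $\beta'$ has compact support disjoint from $\{\pi_0,\dots,\pi_N\}$. Put $\Psi(y)=\int_0^y\beta$. Then every compact subset of $\Omega$ lies in an open set $G\Subset\Omega$ such that, along a subsequence,
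\begin{equation}\label{eq:identity}
\int_G\beta'(\Phi_k)\nabla\Phi_k\cdot(\nabla\Phi_k-f_k)+\int_\Omega b_k\omega_k^2\longrightarrow-\lambda\sum_{i=1}^N\Psi(\pi_i)\alpha_i .
\end{equation}
Here $b_k$ are functions with values in $\beta(\R)$ that vanish outside a fixed compact subset of $U$.
\end{lemma}

\begin{proof}
\emph{Step 1: the choice of $G$.} Choose $\eps>0$ so that $\beta$ is constant on each interval $(\pi_i-2\eps,\pi_i+2\eps)$. After passing to a subsequence, $\Phi_k\to\Phi$ in $L^1(\gamma_i(\rho))$ for almost every $\rho$. By Fatou's lemma, for almost every $\rho$ a further subsequence is bounded in $W^{1,3/2}(\gamma_i(\rho))$, and hence converges uniformly on this curve.

We use this and Lemma \ref{lem:constants} successively for $i=0,\dots,N$. This gives a subsequence and curves $\gamma_i=\gamma_i(\rho^{(i)})$, with $\rho^{(i)}$ as close to $1$ as we wish, such that
\begin{equation}\label{eq:barrier}
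\abs{\Phi_k-\pi_i}<2\eps\qquad\text{on }\gamma_i.
\end{equation}
Let $G$ be the domain bounded by $\gamma_0,\dots,\gamma_N$, and let $G_i$ be the part of $\Omega$ between $\gamma_i$ and $\Gamma_i$. Define
\begin{align*}
b_k&=\beta(\Phi_k), &\Psi_k&=\Psi(\Phi_k) &&\text{in }G,\\
b_k&=\beta(\pi_i), &\Psi_k&=\Psi(\pi_i)+\beta(\pi_i)(\Phi_k-\pi_i) &&\text{in }G_i\ (i\ge1),
\end{align*}
and $b_k=\Psi_k=0$ in $G_0$. By \eqref{eq:barrier}, the traces match on all the curves $\gamma_i$. Thus $b_k,\Psi_k\in W^{1,2}_\loc(\Omega)$, and $\nabla\Psi_k=b_k\nabla\Phi_k$.

\emph{Step 2: the interior identity.} Equation \eqref{eq:NSk} can be written as
\begin{equation}\label{eq:Y}
Y_k:=\nabla\Phi_k-f_k=-\omega_ku_k^\perp+\nu_k\nabla^\perp\omega_k.
\end{equation}
Taking the divergence gives
\begin{equation}\label{eq:head}
\divg Y_k=\omega_k^2+u_k\cdot\nabla^\perp\omega_k=\omega_k^2+\nu_k^{-1}u_k\cdot Y_k.
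\end{equation}
For $i\ge1$, let $\chi_i$ be a smooth function that equals $1$ near $K_i$ and has compact support inside $\gamma_i$. Put $\chi=1-\sum_{i\ge1}\chi_i$. We test \eqref{eq:head} with $\chi b_k$, which has compact support in $\Omega$.

The term $\nu_k^{-1}\int\chi b_ku_k\cdot f_k$ tends to zero. Since $\int_\Omega u_k\cdot\nabla\chi_i=\nu_k\lambda_k\alpha_i$, the transport term equals
\begin{align*}
\frac1{\nu_k}\int_\Omega\chi\,u_k\cdot\nabla\Psi_k
&=\frac1{\nu_k}\sum_{i=1}^N\int_\Omega\Psi_k\,u_k\cdot\nabla\chi_i\\
&=\sum_{i=1}^N\Bigl(\lambda_k\Psi(\pi_i)\alpha_i+\frac{\beta(\pi_i)}{\nu_k}\int_\Omega(\Phi_k-\pi_i)u_k\cdot\nabla\chi_i\Bigr).
\end{align*}
We arrive at
\begin{equation}\label{eq:interior}
\int_G\beta'(\Phi_k)\nabla\Phi_k\cdot Y_k+\int_\Omega b_k\omega_k^2
=\sum_{i=1}^N\bigl(\beta(\pi_i)I_{i,k}-\lambda_k\Psi(\pi_i)\alpha_i\bigr)+o(1),
\end{equation}
where
\[
I_{i,k}=\int_\Omega\chi_i\omega_k^2+\int_\Omega Y_k\cdot\nabla\chi_i-\frac1{\nu_k}\int_\Omega(\Phi_k-\pi_i)u_k\cdot\nabla\chi_i.
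\]

\emph{Step 3: the energy balance at a hole.} It remains to show that $I_{i,k}\to0$. We test \eqref{eq:NSk} with $\xi=\chi_iv_k\in W^{1,2}_0(G_i,\R^2)$ and divide by $\nu_k$. This gives
\begin{equation}\label{eq:hole}
\int_\Omega\nabla u_k:\nabla\xi+\frac1{\nu_k}\int_\Omega\bigl((u_k\cdot\nabla)u_k\cdot\xi-(p_k-\pi_i)\divg\xi\bigr)=o(1).
\end{equation}
Recall that $\xi=\chi_iu_k-\nu_k\lambda_k\chi_iA$. The first term in \eqref{eq:hole} is
\begin{align*}
\int_\Omega\omega_k\curl\xi&=\int_\Omega\chi_i\omega_k^2-\int_\Omega\omega_ku_k^\perp\cdot\nabla\chi_i+o(1)\\
&=\int_\Omega\chi_i\omega_k^2+\int_\Omega Y_k\cdot\nabla\chi_i+o(1).
\end{align*}
Here we used \eqref{eq:Y} and $\int\nabla^\perp\omega_k\cdot\nabla\chi_i=0$, which holds because $\nabla\chi_i$ has compact support in $\Omega$. After an integration by parts, the second term in \eqref{eq:hole} is
\begin{multline*}
-\frac1{\nu_k}\int_\Omega(\Phi_k-\pi_i)u_k\cdot\nabla\chi_i+\frac{\nu_k^2\lambda_k^3}2\int_{\Gamma_i}\abs A^2A\cdot\nn\\
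-\lambda_k\int_\Omega\bigl(\chi_i(u_k\cdot\nabla)u_k-(p_k-\pi_i)\nabla\chi_i\bigr)\cdot A.
\end{multline*}
The boundary term tends to zero. By \eqref{eq:Euler}, the last term converges to $\lambda\int_\Omega\nabla(\chi_i(p-\pi_i))\cdot A$. This integral vanishes, since $\chi_i(p-\pi_i)$ has zero trace. Thus \eqref{eq:hole} says that $I_{i,k}\to0$, and \eqref{eq:identity} follows from \eqref{eq:interior}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:limit}]
By Lemma \ref{lem:work}, it suffices to show that all $\pi_i$ equal $\pi_0=0$. Suppose they do not, and let $\pi^*=\max_{0\le i\le N}\pi_i$. Let $\kappa>0$ be so small that no $\pi_i$ lies in $[\pi^*-2\kappa,\pi^*)$, and put
\[
\beta_\kappa(y)=\vartheta\Bigl(\frac{y-\pi^*+2\kappa}\kappa\Bigr).
\]
We apply Lemma \ref{lem:identity} with $\beta=\beta_\kappa-\beta_\kappa(0)$, and distinguish two cases.

If $\pi^*>0$, then $\beta=\beta_\kappa$. Hence $b_k\ge0$, and $\abs{\Psi(\pi_i)}\le2\kappa$ for all $i$.

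If $\pi^*=0$, then $\beta=\beta_\kappa-1$. Hence $b_k\ge-1$, and $\abs{\Psi(\pi_i)+\pi_i}\le2\kappa$ for all $i$. By Lemma \ref{lem:work}, we have $\liminf_k\int b_k\omega_k^2\ge-W$, while the right hand side of \eqref{eq:identity} is at most $-W+2\kappa\sum_i\abs{\alpha_i}$.

In both cases,
\[
\limsup_{k\to\infty}\int_G\beta_\kappa'(\Phi_k)\nabla\Phi_k\cdot(\nabla\Phi_k-f_k)\le2\kappa\sum_{i=1}^N\abs{\alpha_i}.
\]
We have $2\nabla\Phi_k\cdot(\nabla\Phi_k-f_k)\ge\abs{\nabla\Phi_k}^2-\abs{f_k}^2$, where $f_k\to0$ in $L^2$, and $0\le\beta_\kappa'\le C/\kappa$. It follows that
\[
\limsup_{k\to\infty}\int_G\abs{\nabla(\beta_\kappa\circ\Phi_k)}^2\le C,
\]
with $C$ independent of $\kappa$ and $G$. The set $G$ can be chosen to contain any compact subset of $\Omega$. By lower semicontinuity,
\[
\int_\Omega\abs{\nabla(\beta_\kappa\circ\Phi)}^2\le C\qquad\text{for all small }\kappa>0.
\]

As $\kappa\to0$, the functions $\beta_\kappa\circ\Phi$ therefore converge weakly in $W^{1,2}_\loc(\overline\Omega)$ to the indicator function of $\{\Phi\ge\pi^*\}$. A Sobolev function on a domain that takes only the values $0$ and $1$ is constant. However, the trace of $\beta_\kappa\circ\Phi$ on $\Gamma_i$ is $1$ if $\pi_i=\pi^*$ and $0$ otherwise. Both cases occur, and traces pass to the weak limit. This is a contradiction.
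\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sect:main}

We return to the setting of Section \ref{sect:energy}. Fix a disc $B_*$ that contains $\Omega_0$ and a nonempty open subset of $\R^2\setminus U$. For $v\in H_R$, put $X(v)=\norm{\nabla v}_{L^2(B_*)}$. The Poincar\'e and Sobolev inequalities give $\norm v_{L^4(B_*)}\le CX(v)$, and hence
\begin{equation}\label{eq:core}
\Bigl|\int_{\Omega_0}\bigl(\cE-\abs{\nabla v}^2\bigr)\Bigr|\le C\bigl(\lambda X(v)^2+X(v)\bigr).
\end{equation}
Combining this with \eqref{eq:cell} and Proposition \ref{prop:tails}, we see that every $(R,\lambda)$-solution satisfies
\begin{equation}\label{eq:spread}
\int_{\Omega_m}\abs{\nabla v}^2\le C\bigl(\lambda X(v)^2+X(v)\bigr)+C(m).
\end{equation}
The first constant here is independent of $m$.

\begin{lemma}\label{lem:apriori}
There are $R_0$ and $X_0$ such that $X(v)\le X_0$ for all $(R,\lambda)$-solutions with $R\ge R_0$ and $\lambda\in[0,1]$.
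\end{lemma}

\begin{proof}
Otherwise there are $(R_k,\lambda_k)$-solutions $\tilde v_k$ with $R_k\to\infty$, $\lambda_k\to\lambda$, and $X_k=X(\tilde v_k)\to\infty$. Let $v_k=\tilde v_k/X_k$. By \eqref{eq:spread},
\[
\limsup_{k\to\infty}\int_{\Omega_m}\abs{\nabla v_k}^2\le C\lambda\qquad\text{for every }m.
\]
Since $X(v_k)=1$, this shows that $\lambda>0$. It also shows that a subsequence of $v_k$ converges weakly in $W^{1,2}_\loc(\overline\Omega,\R^2)$ to a field $v$ with $\nabla v\in L^2(\Omega)$.

Put $\nu_k=1/(\lambda_kX_k)$. Then $\nu_k\to0$, and $u_k=(A+\tilde v_k)/X_k=v_k+\nu_k\lambda_kA$ solves \eqref{eq:NSk} with $f_k=\nu_k^2\lambda_kf$. Dividing the inequality $\int_{\Omega_m}\cE\le C$ of Proposition \ref{prop:tails} by $X_k^2$, we get
\[
\limsup_{k\to\infty}\int_{\Omega_m}\abs{\nabla v_k}^2\le\lambda\int_{\Omega_m}(v\cdot\nabla)v\cdot A.
\]
As $m\to\infty$, the left hand side is non-decreasing and the right hand side tends to $W$. Thus \eqref{eq:work} holds, and $W\ge1$ because $X(v_k)=1$. This contradicts Proposition \ref{prop:limit}.
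\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $R\ge R_0$. By the Riesz representation theorem, \eqref{eq:truncated} is an equation $v=\mathcal T(\lambda,v)$ in $H_R$. The map $\mathcal T$ is continuous and compact, since $H_R$ embeds compactly in $L^4$, and $\mathcal T(0,\cdot)$ is constant. The set $\Omega\cap B_R$ lies in some $\Omega_m$. So, by Lemma \ref{lem:apriori} and \eqref{eq:spread}, the solutions for $\lambda\in[0,1]$ form a bounded subset of $H_R$. The Leray--Schauder theorem now gives an $(R,1)$-solution $v_R$.

For this solution, \eqref{eq:core} yields $\sum_jT_{j,0}=-\int_{\Omega_0}\cE\le C$. By Proposition \ref{prop:tails}, it follows that $\abs{T_{j,m}}\le C$ for all $j$ and $m$. Summing \eqref{eq:cell} and using \eqref{eq:A}, we find that $u_R=A+v_R$ satisfies
\begin{equation}\label{eq:final}
\int_{\Omega_0}\abs{\nabla u_R}^2\le C,\qquad
\int_{\{m<s_j<n\}}\abs{\nabla u_R}^2\le C\Bigl(1+\sum_{i=m}^{n-1}r_{j,i}\Bigr)
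\end{equation}
for all $j$ and $0\le m<n$, with $C$ independent of $R$, $m$, and $n$.

Along a sequence $R\to\infty$, the fields $u_R$ converge to a field $u$, weakly in $W^{1,2}_\loc(\overline\Omega,\R^2)$ and strongly in $L^4$ on bounded sets. The equation, the trace, and the bounds \eqref{eq:final} pass to the limit. So do the fluxes, since fields in $H_R$ have zero flux through every outlet. Hence $u$ is a weak solution of \eqref{eq:NS}.

Under the additional assumption of the theorem, Corollary \ref{cor:curves} shows that $\sum_ir_{j,i}<\infty$ for every $j$. Then $\nabla u\in L^2(\Omega)$ by \eqref{eq:final}.
\end{proof}

To obtain Theorem \ref{thm:growth}, we translate \eqref{eq:final} into Cartesian coordinates.

\begin{proof}[Proof of Theorem \ref{thm:growth}]
Let $\sigma(y)$ be the midpoint of the cross-section $D\cap\{x_1=y\}$. Since $g_\pm$ are Lipschitz, we have $g(y)\le Cy$ and $\delta(\sigma(y))\approx g(y)$ for $y\ge1$. In particular, the outlet is passable. It suffices to prove the estimate for large $y$. Write $s=s_j$ and $S(y)=s(\sigma(y))$, and note that $S(y)\to\infty$ as $y\to\infty$.

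Fix a small $c>0$, so that $cg(y)\le y/2$ and $g\approx g(y)$ within distance $cg(y)$ of $y$. On this interval, $\abs{S-S(y)}\le C$, because $\abs{\nabla s}\le4/\delta$. The function $\Lambda=\log(1+\abs{s-S(y)})$ has Dirichlet integral $4$ over $U$. By the Cauchy--Schwarz inequality and Fubini's theorem, there are $y_-\in(y-cg(y),y)$ and $y_+\in(y,y+cg(y))$ such that $\int\abs{\partial_2\Lambda}\dd x_2\le C$ on the cross-sections at $y_\pm$. Since $\Lambda\le C$ at their midpoints, we conclude that $\abs{s-S(y)}\le C_3$ on both cross-sections, with $C_3$ independent of $y$.

Now let $y<y'$, and let $D'$ be the part of $D$ between the cross-sections at $y_-$ and $(y')_+$. These two cross-sections form the relative boundary of $D'$ in $U$. The connected sets
\[
\{s>\max(S(y),S(y'))+C_3\}\quad\text{and}\quad\{s<\min(S(y),S(y'))-C_3\}
\]
avoid them. The first set is unbounded. For large $y$, the second contains the point $\varphi(0,0)$, which is not in $D'$. Hence neither set meets $D'$.

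Thus $D'$ is covered, up to a null set, by consecutive cells $Q_{j,i}$, all but a bounded number of which are crossed by $\sigma|_{[y,y']}$. By Corollary \ref{cor:curves} and \eqref{eq:rbounded}, the sum of the corresponding $r_{j,i}$ is at most $C(1+F_j^2\int_y^{y'}g^{-3})$. The claim follows from \eqref{eq:final}.
\end{proof}

\begin{rem}\label{rem:narrow}
The existence statement remains true if passability is replaced by the weaker condition that, for every $j$ and every $\theta>0$,
\[
\sup_{n\ge0}\Bigl(r_{j,n}-\theta\sum_{0\le i<n}r_{j,i}\Bigr)<\infty.
\]
This allows the widths to tend to zero, and holds for instance when $\ell_{j,m+1}/\ell_{j,m}\to1$.

Indeed, drop the index $j$ and put $L_m=\sup_{n\ge m}\bigl(C_2r_n-\sum_{m\le i<n}r_i\bigr)$, which is finite. Suppose that $T_m<-L_m$. Then \eqref{eq:alt1} and \eqref{eq:alt2} give inductively
\[
T_n\le T_m-\sum_{m\le i<n}r_i<-C_2r_n\qquad\text{for }n=m,m+3,m+6,\dots,
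\]
which is impossible because $T_n=0$ for large $n$. Hence $\int_{\Omega_m}\cE\le C(m)$. This bound suffices for \eqref{eq:spread} and Lemma \ref{lem:apriori}, and these in turn suffice for the Leray--Schauder argument and the passage to the limit $R\to\infty$. We do not know whether solutions exist when an outlet carries flux through arbitrarily abrupt constrictions.
\end{rem}

\begin{thebibliography}{99}

\bibitem{Amick}
C.~J. Amick.
Existence of solutions to the nonhomogeneous steady Navier--Stokes equations.
\emph{Indiana Univ. Math. J.}, 33:817--830, 1984.

\bibitem{AF}
C.~J. Amick and L.~E. Fraenkel.
Steady solutions of the Navier--Stokes equations representing plane flow in channels of various types.
\emph{Acta Math.}, 144:83--151, 1980.

\bibitem{Ancona}
A.~Ancona.
On strong barriers and an inequality of Hardy for domains in $\R^n$.
\emph{J. London Math. Soc. (2)}, 34:274--290, 1986.

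\bibitem{CKPX}
M.~Chipot, K.~Kaulakyt\.e, K.~Pileckas, and W.~Xue.
On nonhomogeneous boundary value problems for the stationary Navier--Stokes equations in 2D symmetric semi-infinite outlets.
arXiv:1505.07384, 2015.

\bibitem{Galdi}
G.~P. Galdi.
\emph{An Introduction to the Mathematical Theory of the Navier--Stokes Equations: Steady-State Problems}.
Springer, second edition, 2011.

\bibitem{GKRS}
F.~Gazzola, M.~V. Korobkov, X.~Ren, and G.~Sperone.
The steady Navier--Stokes equations in a system of unbounded channels with sources and sinks.
arXiv:2505.14642, 2025.

\bibitem{Heywood}
J.~G. Heywood.
On uniqueness questions in the theory of viscous flow.
\emph{Acta Math.}, 136:61--102, 1976.

\bibitem{KO}
I.~Kangasniemi and J.~Onninen.
Continuity for Sobolev mappings with null Lagrangian bounds.
arXiv preprint, 2025.

\bibitem{KaP}
L.~V. Kapitanskii and K.~Pileckas.
On spaces of solenoidal vector fields and boundary value problems for the Navier--Stokes equations in domains with noncompact boundaries.
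\emph{Trudy Mat. Inst. Steklov.}, 159:5--36, 1983.

\bibitem{KP}
K.~Kaulakyt\.e and K.~Pileckas.
On the nonhomogeneous boundary value problem for the Navier--Stokes system in a class of unbounded domains.
\emph{J. Math. Fluid Mech.}, 14:693--716, 2012.

\bibitem{KX}
K.~Kaulakyt\.e and W.~Xue.
Nonhomogeneous boundary value problem for the steady Navier--Stokes equations in 2D symmetric domains with several outlets to infinity.
arXiv:1508.07662, 2015.

\bibitem{KLW}
M.~V. Korobkov, W.~Lyu, and S.~Weng.
On the existence of helical invariant solutions to steady Navier--Stokes equations.
\emph{Math. Ann.}, 2024.

\bibitem{KPR}
M.~V. Korobkov, K.~Pileckas, and R.~Russo.
Solution of Leray's problem for stationary Navier--Stokes equations in plane and axially symmetric spatial domains.
\emph{Ann. of Math. (2)}, 181:769--807, 2015.

\bibitem{KPRbook}
M.~V. Korobkov, K.~Pileckas, and R.~Russo.
\emph{The Steady Navier--Stokes System: Basics of the Theory and the Leray Problem}.
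Birkh\"auser, 2024.

\bibitem{LS}
O.~A. Ladyzhenskaya and V.~A. Solonnikov.
Determination of solutions of boundary value problems for stationary Stokes and Navier--Stokes equations having an unbounded Dirichlet integral.
\emph{Zap. Nauchn. Sem. LOMI}, 96:117--160, 1980.

\bibitem{Leray}
J.~Leray.
\'Etude de diverses \'equations int\'egrales non lin\'eaires et de quelques probl\`emes que pose l'hydrodynamique.
\emph{J. Math. Pures Appl.}, 12:1--82, 1933.

\bibitem{MF}
H.~Morimoto and H.~Fujita.
A remark on the existence of steady Navier--Stokes flows in a certain two-dimensional infinite channel.
\emph{Tokyo J. Math.}, 25:307--321, 2002.

\bibitem{Neustupa}
J.~Neustupa.
A new approach to the existence of weak solutions of the steady Navier--Stokes system with inhomogeneous boundary data in domains with noncompact boundaries.
\emph{Arch. Ration. Mech. Anal.}, 198:331--348, 2010.

\bibitem{Pommerenke}
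Ch. Pommerenke.
\emph{Boundary Behaviour of Conformal Maps}.
Springer, 1992.

\bibitem{Takeshita}
A.~Takeshita.
A remark on Leray's inequality.
\emph{Pacific J. Math.}, 157:151--158, 1993.

\bibitem{Zhang}
Z.~Zhang.
Leray's problem for the stationary Navier--Stokes equations with low-regularity data in planar and three-dimensional axisymmetric Lipschitz domains.
arXiv:2611.29707, 2026.

\end{thebibliography}

\end{document}
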